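# The near-critical $k$-point function and super-Brownian limits for high-dimensional percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blanc-Renaudie and Hutchcroft proved that the $k$-point function of critical high-dimensional percolation is asymptotic to $V^{k-2}A^{2k-3}$ times a sum of tree diagrams, and that large critical clusters converge to super-Brownian excursion. Under the same hypotheses, we extend both theorems to the whole near-critical window, on both sides of $p_c$. The probability that $k$ distant points lie in one finite cluster is given by the same formula, with the same constants, once the Green's function is given a killing rate proportional to $|p-p_c|$. The distances between the points need not be comparable. Finite clusters at $p_c+\varepsilon$ and $p_c-\varepsilon$ have the same scaling limit, and without the restriction to finite clusters the limit above $p_c$ is supercritical super-Brownian motion.

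## 1 Introduction

Above the upper critical dimension $d_c=6$, Bernoulli percolation should behave at large scales like branching random walk. Blanc-Renaudie and Hutchcroft [BH] recently confirmed this at the critical point. They proved the conjecture of Aizenman and Newman [AN] on the $k$-point function and identified the scaling limit of large clusters.

Branching random walk is just as explicit away from criticality. Lowering the mean number of offspring gives the Green's function a mass, and a supercritical process conditioned to die out is a subcritical one. Percolation has no exact duality of this kind. Moreover, the event that two points lie in the same *finite* cluster is not monotone, so even the tree-graph inequality is not available for it. We show that the branching picture nevertheless holds to first order throughout the near-critical window.

We consider bond percolation on $\mathbb Z^d_L$, where distinct $x,y\in\mathbb Z^d$ are adjacent if $\|x-y\|_1\le L$. Let $G$ be the Green's function of nearest-neighbour simple random walk. As in [BH], we assume that $d>6$ and that, as $\|x-y\|\to\infty$,
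$$\mathbb P_{p_c}(x\leftrightarrow y)\sim A\,G(x,y),\tag{A}$$
$$\mathbb P_{p_c}(F^1_x\cap F^2_y\mid x\leftrightarrow y)\to\mathbb P_{\rm IIC}(F^1)\,\mathbb P_{\rm IIC}(F^2).\tag{B}$$
Here $F^1,F^2$ are arbitrary cylinder events, subscripts denote translation, and $\mathbb P_{\rm IIC}$ is the incipient infinite cluster measure. Both conditions hold if $d$ is large, or if $d>6$ and $L$ is large [Ha, HHS, BH].

### 1.1 The $k$-point function

For $\mathbf x=(x_1,\dots,x_k)$ define
$$T_p(\mathbf x)=\mathbb P_p(x_1,\dots,x_k\text{ belong to the same finite cluster}).$$
For $p\le p_c$ this is the usual $k$-point function. Let $P$ be the transition matrix of simple random walk and put $G_s=(1+s-P)^{-1}$ for $s\ge0$.

Let $\mathsf{Tr}(k)$ be the set of trees with leaves $1,\dots,k$ and unlabelled internal vertices of degree three. We define
$$G_s(\mathbf x)=\sum_{\mathcal T\in\mathsf{Tr}(k)}\ \sum_{\substack{\Phi:V(\mathcal T)\to\mathbb Z^d\\ \Phi(i)=x_i}}\ \prod_{\{u,v\}\in E(\mathcal T)}G_s(\Phi(u),\Phi(v)),\qquad G(\mathbf x)=G_0(\mathbf x).$$
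Write $\operatorname{sep}(\mathbf x)$ and $\operatorname{diam}(\mathbf x)$ for the least and greatest distance between two of the points. The main theorem of [BH] states that there is $V>0$ such that
$$T_{p_c}(\mathbf x)\sim V^{k-2}A^{2k-3}G(\mathbf x)\qquad\text{as }\operatorname{sep}(\mathbf x)\to\infty.\tag{1.1}$$
It is also shown there that the number $d_{\rm piv}(x,y)$ of open pivotals satisfies $\mathbb E_{p_c}[d_{\rm piv}(x,y);x\leftrightarrow y]\sim AC_{\rm piv}(G*G)(x,y)$ for a constant $C_{\rm piv}>0$. We set
$$s(p)=C_{\rm piv}\,\frac{|p-p_c|}{p_c}.$$

**Theorem 1.1 (The near-critical $k$-point function).** *Suppose that $d>6$ and that (A) and (B) hold. For each $k\ge2$ there exist $c,\varepsilon_0>0$ such that*
$$T_p(\mathbf x)=V^{k-2}A^{2k-3}G_{s(p)}(\mathbf x)+o\big(G_{cs(p)}(\mathbf x)\big)$$
*as $\operatorname{sep}(\mathbf x)\to\infty$, uniformly in $p\in[p_c-\varepsilon_0,p_c+\varepsilon_0]$. In particular,*
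$$T_p(\mathbf x)\sim V^{k-2}A^{2k-3}G_{s(p)}(\mathbf x)$$
*whenever $\operatorname{sep}(\mathbf x)\to\infty$ and $|p-p_c|\operatorname{diam}(\mathbf x)^2$ stays bounded.*

The case $p=p_c$ is (1.1), and no new constant is needed away from $p_c$.

### 1.2 Super-Brownian scaling limits

Let $K$ be the cluster of the origin, and let $d_\#$ be its chemical, pivotal or resistance distance. With the constants $C_\#$ of [BH], put
$$X_r=\Big(K,\ \frac{d_\#+\mathbf 1_{x\ne y}}{C_\#r^2},\ \frac{\mu_K}{A^2Vr^4},\ \frac{\Phi_K}{r},\ 0\Big),$$
where $\mu_K$ is counting measure and $\Phi_K$ is the inclusion into $\mathbb R^d$.

Let $\mathbb N$ be the canonical measure of the continuum random tree $X$ with its Brownian embedding. As in [BH], the branching mechanism is $u^2/2$ and the spatial generator is $\Delta/2d$. We write $\sigma$ for the total mass of $X$ or of $X_r$, so that $\mathbb N[1-e^{-h\sigma}]=\sqrt{2h}$. Let $X^t$ be the restriction of $X$ to the closed ball of radius $t$ about the root, let $\sigma_t$ be its mass, and let $Z_t=d\sigma_t/dt$. Define $X^t_r$ and its mass $\sigma_t$ in the same way.

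**Theorem 1.2 (The near-critical scaling limit).** *Suppose that $d>6$ and that (A) and (B) hold. Let $r\to\infty$ and $C_{\rm piv}r^2(p-p_c)/p_c\to\lambda\in\mathbb R$. Let $F$ be bounded, continuous in the rooted Gromov–Hausdorff–Prokhorov-function topology, and zero on all spaces of mass less than some $a>0$.*

1. *For each of the three distances,*
$$AVr^2\,\mathbb E_p\big[F(X_r);|K|<\infty\big]\to\mathbb N\big[e^{-\lambda^2\sigma/2}F(X)\big].$$
2. *For the chemical distance and each $t>0$,*
$$AVr^2\,\mathbb E_p\big[F(X_r^t)\big]\to\mathbb N\big[e^{\lambda Z_t-\lambda^2\sigma_t/2}F(X^t)\big].$$

At $p=p_c$, part 1 is [BH, Theorem 6.1]. Its limit is even in $\lambda$, which is the expected duality. Part 2 includes infinite clusters. Its limit is the canonical measure for the branching mechanism $u^2/2-\lambda u$ [AD].

The theorems also express the off-critical amplitudes in terms of critical constants.

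**Corollary 1.3.** *Under the same hypotheses, as $p\to p_c$ from either side,*
$$\mathbb E_p\big[|K|^m;|K|<\infty\big]\sim(2m-3)!!\,V^{m-1}A^{2m-1}s(p)^{1-2m}\qquad(m\ge1).$$
*Moreover, $\theta(p):=\mathbb P_p(|K|=\infty)\sim 2s(p)/(AV)$ as $p\downarrow p_c$.*

**Remark 1.4 (Earlier work).** At $p_c$, the case of (1.1) with comparable distances was proved independently in [CCHS]; see also [CCFK] for the convergence of the range.

Below $p_c$, the case $k=2$ is known in stronger forms, due to Blanc-Renaudie [B] and, for $d\ge15$, to Liu and Slade [LS]. The asymptotics of the subcritical susceptibility are in [BN, B], and near-critical bounds are in [HMS, CHS, PS].

Above $p_c$, Hutchcroft [H1] obtained up-to-constants estimates for finite clusters on nonamenable graphs. Gu, Hutchcroft and Li [GHL] treated the infinite cluster on $\mathbb Z^d$, leaving large finite clusters open. The recent preprint [O] concerns the slightly supercritical one-arm probability. The auxiliary tail bounds of Proposition 3.4 may overlap with it, and we claim no priority for them.

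To our knowledge, Theorem 1.1 is new for all $k$ when $p>p_c$ and for $k\ge3$ when $p<p_c$, and Theorem 1.2 is new for $\lambda\neq0$.

**Remark 1.5 (Beyond the window).** When $|p-p_c|\operatorname{diam}(\mathbf x)^2\to\infty$, Theorem 1.1 gives only exponential decay on the scale $|p-p_c|^{-1/2}$. We do not determine the exact rate.

Some restriction is needed for the ratio statement. For $L=1$, the decay rate of $T_p(0,ne_1)$ is analytic on $(0,p_c)$ [CCC] and diverges as $p\downarrow0$. The decay rate of $G_{s(p)}(0,ne_1)$ is analytic and bounded there. The two rates therefore differ at values of $p$ arbitrarily close to $p_c$.

### 1.3 Organization

- Section 2 collects estimates on Green's functions and on changing the parameter.
- Section 3 proves a tree-graph inequality for finite supercritical clusters.
- Section 4 proves Theorem 1.1 below $p_c$ by thinning the critical configuration.
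- Section 5 passes through $p_c$ by analytic continuation in $\lambda$ and completes the proofs. Section 3 supplies the bounds that make this possible for the pointwise $k$-point function.

## 2 Preliminaries

From now on $\varepsilon=|p-p_c|$ is small, $\xi=\varepsilon^{-1/2}$, and $\mathsf A_k=V^{k-2}A^{2k-3}$. Constants may depend on $d$, $L$ and $k$. We write $D$ for the degree, $K_x$ for the cluster of $x$, $B_r(x)$ for a Euclidean ball, $B_r=B_r(0)$, and $\langle x\rangle=\max(1,\|x\|)$. Let $\tau_p(x,y)=\mathbb P_p(x\leftrightarrow y)$ and $\chi(p)=\mathbb E_p|K|$. A superscript $H$ denotes percolation on a subgraph $H$.

We use three known consequences of (A) in dimensions $d>6$. By [AN, BA],
$$\chi(p)\asymp\varepsilon^{-1}\ \ (p<p_c),\qquad\mathbb P_{p_c}(|K|\ge n)\asymp n^{-1/2}.\tag{2.1}$$
By [KN, HMS] (see also [CHS, PS]), for $p\le p_c$,
$$\tau_p(0,x)\le C\langle x\rangle^{2-d}e^{-c\sqrt\varepsilon\|x\|},\qquad\mathbb P_p(K\not\subset B_R)\le CR^{-2}e^{-c\sqrt\varepsilon R}.\tag{2.2}$$
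By [Ai] (see [KN, Section 4]), for a cube $Q$ of side $b$,
$$\mathbb P_{p_c}(\text{some cluster has at least }ub^4\text{ vertices in }Q)\le Cb^de^{-cu}.\tag{2.3}$$

### 2.1 Tree diagrams

For $0\le s\le1$ we have the standard bounds
$$c\langle x\rangle^{2-d}e^{-C\sqrt s\|x\|}\le G_s(0,x)\le C\langle x\rangle^{2-d}e^{-c\sqrt s\|x\|}.\tag{2.4}$$
Together with the triangle inequality they give
$$G_s(u,z)G_s(z,v)\le CG_{cs}(u,v)\big(G(u,z)+G(z,v)\big).\tag{2.5}$$

Let $\mathsf{TrSub}(k,\ell)$ be the set of trees obtained by inserting $\ell$ labelled vertices of degree two into a tree of $\mathsf{Tr}(k)$. For such a tree, $G_{\mathcal T}(\mathbf x;\mathbf z)$ is its diagram with lines $G$, leaves at $\mathbf x$, labelled vertices at $\mathbf z$, and branch points summed over. Let $G(\mathbf x;\mathbf z)$ be the sum of these over $\mathcal T$. By (2.5), for every ball $B$ of radius $R\ge1$,
$$\sum_{z_\ell\in B}G(\mathbf x;z_1,\dots,z_\ell)\le C\ell R^2\,G(\mathbf x;z_1,\dots,z_{\ell-1}).\tag{2.6}$$

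Writing each line as an integral over paths of the continuous-time walk defines a measure $\mathbf M_{\mathbf x}$ on trees of paths. If $O$ is the total duration of the paths and $O_B$ is the time they spend in $B$, then
$$\mathbf M_{\mathbf x}[e^{-sO}]=G_s(\mathbf x),\qquad\mathbf M_{\mathbf x}[O_B^\ell]=\sum_{\mathbf z\in B^\ell}G(\mathbf x;\mathbf z).\tag{2.7}$$

**Lemma 2.1.** *(a) Let $(\mathbf x,z)$ be the tuple with one more leaf. For $0<s\le1$,*
$$\sum_zG_s(\mathbf x,z)=-\frac1s\,\partial_sG_s(\mathbf x)\le\frac C{s^2}G_{s/2}(\mathbf x),\qquad G_s(\mathbf x,z)\le CG_{cs}(\mathbf x).$$
*(b) If $\mathbf x\subset B_r$ with $r\geq1$, then for $M\ge1$,*
$$\mathbf M_{\mathbf x}[O]\le Cr^2G(\mathbf x),\qquad\mathbf M_{\mathbf x}[O-O_{B_{Mr}}]\le CM^{4-d}r^2G(\mathbf x),\qquad G_s(\mathbf x)\ge e^{-Csr^2}G(\mathbf x).$$

*Proof of Lemma 2.1.* (a) The new leaf is attached to an edge of a tree in $\mathsf{Tr}(k)$. Summing over $z$ gives a factor $1/s$ and replaces that edge by $G_s*G_s=-\partial_sG_s$. The resolvent identity bounds this by $(2/s)G_{s/2}$. The second estimate follows from (2.5) and the boundedness of $G*G$.

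(b) Cut an edge of $\mathcal T\in\mathsf{Tr}(k)$. Each half is a rooted tree, and its diagram is a function $\rho\ge0$ of the position of the root. For a single leaf, $\rho$ is a point mass. Otherwise $\rho=(G\rho')(G\rho'')$, where $\rho',\rho''$ belong to the two subtrees. Write $|\rho|$ for the sum of $\rho$. We claim that
$$\rho(B_{Cr})\ge\tfrac12|\rho|,\qquad G\rho\ge c|\rho|r^{2-d}\text{ on }B_r,\qquad G\rho(z)\le C|\rho|\|z\|^{2-d}\text{ for }\|z\|\ge Cr.$$
This is clear for a leaf. If it holds for $\rho'$ and $\rho''$, then $|\rho|\ge c|\rho'||\rho''|r^{4-d}$. Hence $\rho(z)\le C|\rho|r^{d-4}\|z\|^{4-2d}$ for $\|z\|\ge Cr$. As $d>4$, the claim for $\rho$ follows with new constants.

If $\rho_1,\rho_2$ are the two halves, the diagram of $\mathcal T$ equals $\langle\rho_1,G\rho_2\rangle\ge c|\rho_1||\rho_2|r^{2-d}$. Subdividing the cut edge at $z$ gives $G\rho_1(z)G\rho_2(z)$. Summing over $\|z\|>Mr$ proves the second bound for large $M$. With (2.6), this gives the first two bounds in general. The third follows from Jensen's inequality. ∎

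### 2.2 Changing the parameter

Explore $K$ breadth first, querying the edges that touch it one at a time. Stop when $n$ vertices have been found or the cluster is exhausted, and let $K^{[n]}$ be the set of vertices found. Call a random variable *$n$-local* if this exploration determines it.

Each outcome of the exploration has probability $p^i(1-p)^j$ with $i+j\le Dn$. For complex $p$ with real part near $p_c$,
$$|p^i(1-p)^j|\le e^{C(\operatorname{Im}p)^2(i+j)}(\operatorname{Re}p)^i(1-\operatorname{Re}p)^j.\tag{2.8}$$
The next lemma is a version of the entropic comparisons of [DM, H3].

**Lemma 2.2.** *If $F\ge0$ is $n$-local and $p,q$ are near $p_c$, then in every subgraph $H$,*
$$\mathbb E^H_{(p+q)/2}[F]\le e^{C(p-q)^2n}\sqrt{\mathbb E^H_p[F]\,\mathbb E^H_q[F]}.\tag{2.9}$$
*Moreover, on either side of $p_c$,*
$$\mathbb P_p(|K|\ge n)\le C(n^{-1/2}+\varepsilon),\qquad\mathbb P_p(K\not\subset B_\xi)\le C\varepsilon.\tag{2.10}$$

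*Proof of Lemma 2.2.* The arithmetic mean of $p$ and $q$ is at most $e^{C(p-q)^2}$ times their geometric mean, and the same holds for $1-p$ and $1-q$. Multiplying over the queried edges and applying Cauchy–Schwarz gives (2.9).

For $p>p_c$, take $q=p_c-3\varepsilon$. The same inequality bounds the Hellinger affinity of the laws of $K$ at $p$ and $q$ from below by
$$\mathbb E_{p_c-\varepsilon}\big[e^{-C\varepsilon^2|K|}\big]\ge1-C\varepsilon^2\chi(p_c-\varepsilon)\ge1-C\varepsilon.$$
Thus $\mathbb P_p(E)\le2\mathbb P_q(E)+C\varepsilon$ for every event $E$ determined by $K$. Now (2.10) follows from (2.1) and (2.2). ∎

## 3 A tree-graph inequality for finite clusters

The goal of this section is the following bound, in which the points may coincide.

**Theorem 3.1.** *For each $k\ge2$ there exist $c,C>0$ such that $T_p(\mathbf x)\le CG_{c\varepsilon}(\mathbf x)$ for all $\mathbf x$ and all $p$ near $p_c$.*

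For $p\le p_c$ this follows from the tree-graph inequality [AN], (2.2) and (2.4). We assume $p>p_c$ for the rest of the section. We show first that finite clusters are unlikely to have large capacity, and then that large clusters do have large capacity. Reimer's inequality converts the resulting tail bounds into a pointwise estimate.

### 3.1 Capacity and tail estimates

The potential of a measure $\pi$ on $\mathbb Z^d$ is the function $y\mapsto\sum_z\pi(z)\langle z-y\rangle^{2-d}$. Let $\operatorname{Cap}(W)$ be the largest mass of a measure on $W$ whose potential is everywhere at most $1$. This is increasing in $W$, and the uniform measure shows that
$$\operatorname{Cap}(W)\ge c|W|^{1-2/d}\ge c|W|^{5/7}.$$

The next lemma combines a form of Hutchcroft's sprinkled cluster repulsion inequality [H2, Proposition 2.1] with the differential inequality of Duminil-Copin and Tassion [DT]. For other uses of capacity in this setting, see [ASS].

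**Lemma 3.2.** $\mathbb E_p\big[e^{c\varepsilon^2\operatorname{Cap}(K)}-1;|K|<\infty\big]\le\theta(p)\le C\varepsilon$.

*Proof of Lemma 3.2.* Put $q=p_c+\varepsilon/2$. For finite $W$, let $\partial W$ be the set of oriented edges leaving $W$, and let $u_W(v)=\mathbb P_q(v\leftrightarrow\infty\text{ off }W)$. We first prove that
$$\sum_{e\in\partial W}u_W(e^+)\ge c\varepsilon\operatorname{Cap}(W).\tag{3.1}$$

Let $\chi^W_t(v)$ be the mean size of the cluster of $v$ in $\mathbb Z^d\setminus W$ at parameter $t$. Define
$$\gamma(v)=\limsup_{t\uparrow p_c}\chi_t^W(v)/\chi(t)\le1.$$
For $z\in W$, split a path from $z$ at its last exit from $W$. The BK inequality gives
$$\chi(t)\le|W|+\sum_{e\in\partial W}\tau_{p_c}(z,e^-)\chi_t^W(e^+).$$
Hence $1\le\sum_e\tau_{p_c}(z,e^-)\gamma(e^+)$. Integrating against a measure on $W$ of potential at most $1$ yields $\operatorname{Cap}(W)\le C\sum_e\gamma(e^+)$.

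For a finite set $S\ni v$ disjoint from $W$, let
$$\varphi_t(S)=t\sum_{e\in\partial S,\ e^+\notin W}\mathbb P_t(v\leftrightarrow e^-\text{ in }S).$$
Splitting at the first exit from $S$ gives $\chi_t^W(v)\le|S|+\varphi_t(S)\chi(t)$ for $t<p_c$. Therefore $\varphi_t(S)\ge\gamma(v)$ for all $t\ge p_c$.

Let $f(t)$ be the probability that $v$ is connected off $W$ to the complement of a large box. The inequality of [DT], applied in the graph $\mathbb Z^d\setminus W$, states that
$$f'(t)\ge\frac{1-f(t)}{t(1-t)}\inf_S\varphi_t(S).$$
Integrating from $p_c$ to $q$ and enlarging the box gives $u_W(v)\ge c\varepsilon\gamma(v)$. This proves (3.1).

Now use the monotone coupling, and let $\eta=(p-q)/(1-q)\ge\varepsilon/2$. Let $W_0$ be the $q$-cluster of the origin. While $W_j$ is finite, choose an untested edge $e_j\in\partial W_j$ and test whether it is $p$-open. If it is, form $W_{j+1}$ by adding the $q$-cluster of $e_j^+$ off $W_j$. Otherwise put $W_{j+1}=W_j$. Stop when no untested boundary edge remains.

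Given the past, step $j$ makes the set infinite with probability $\eta u_{W_j}(e_j^+)$. Hence
$$\mathbf 1(|W_j|<\infty)\prod_{i<j}\big(1-\eta u_{W_i}(e_i^+)\big)^{-1}$$
is a martingale of mean at most $1$. If the $p$-cluster $K$ is finite, the process stops at $K$ having tested every edge of $\partial K$. Throughout the process we then have $u_{W_i}\ge u_K$ on the complement of $K$. Fatou's lemma and (3.1) give $\mathbb E_p[e^{c\varepsilon^2\operatorname{Cap}(K)};|K|<\infty]\le1$. Subtract $\mathbb P_p(|K|<\infty)$ and use (2.10). ∎

The following is a regularity estimate in the style of Kozma and Nachmias [KN].

**Lemma 3.3.** *There exist $c_0,\delta,C>0$ such that for every subgraph $H$ and every $n\le\varepsilon^{-2-\delta}$,*
$$\mathbb P_p^H\big(|K^{[n]}|=n,\ \operatorname{Cap}(K^{[n]})<c_0n\big)\le Ce^{-n^\delta}.$$

*Proof of Lemma 3.3.* It suffices to prove the bound $Ce^{-n^{2\delta}}$ at $p_c$ for all $n$. Indeed, $n\le\varepsilon^{-2-\delta}$ implies $\varepsilon^2n\le n^{\delta/2}$, and we can apply (2.9) with endpoints $p_c$ and $p_c+2\varepsilon$.

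For each power of two $b$, partition $\mathbb Z^d$ into cubes of side $b$. Call a cube *dense* if it contains at least $b^{9/2}$ vertices of $K^{[n]}$. Delete from $K^{[n]}$ all vertices in dense cubes of side at least a large constant $b_0$. Counting measure on what remains has potential at most $Cb_0^2+C\sum_bb^{9/2+2-d}$, which is bounded because $d\ge7$. So it is enough to show that at most $n/2$ vertices are deleted.

Given a cube $Q$ of side $b$, let $Q^+$ be the concentric cube of side $b^d$. Consider percolation on all edges of $\mathbb Z^d_L$ inside $Q^+$. Call $Q$ *bad* if either of the following holds:

- some cluster in $Q^+$ has at least $b^{17/4}$ vertices in $Q$;
- at least $b^{1/4}$ clusters in $Q^+$ join $Q$ to the inner boundary of $Q^+$.

Every dense cube is bad. By (2.2), a single such crossing has probability at most $Cb^d\,b^{-2d}\le1/2$. The BK inequality and (2.3) therefore show that $Q$ is bad with probability at most $\beta_b=Ce^{-cb^{1/4}}$.

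Divide the cubes of side $b$ into at most $Cb^{d^2}$ classes, so that the sets $Q^+$ within a class are disjoint. Fix a class and run the exploration, revealing all of $Q^+$ when an edge of $Q^+$ is first queried. At most $Dn$ cubes of the class are revealed, including all those that meet $K^{[n]}$. Each is bad with conditional probability at most $\beta_b$. Thus the class contains more than $y$ dense cubes with probability at most $e^{2Dn\beta_b-y}$.

Take $y=cnb^{-a}$ with $a=d^2+d+1$, and choose $b_0$ so that $2Dn\beta_b\le y/2$ for $b\ge b_0$. Outside an event of probability $Ce^{-c\sqrt n}$, there are then at most $nb^{-d-1}$ dense cubes of each side $b\in[b_0,n^{1/(2a)}]$. These cubes contain at most $n/b$ vertices.

A union bound over the cubes within distance $Ln$ of the origin shows that, for small $\delta$, no cube of side $b\in(n^{1/(2a)},n]$ is dense outside an event of probability $Ce^{-n^{2\delta}}$. Larger cubes cannot be dense. So at most $2n/b_0$ vertices are deleted. ∎

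**Proposition 3.4.** *There exists $\alpha>0$ such that for all $n\ge1$ and $R\ge\xi$,*
$$\mathbb P_p(n\le|K|<\infty)\le Cn^{-1/2}e^{-c(\varepsilon^2n)^\alpha},\qquad\mathbb P_p(K\not\subset B_R,\ |K|<\infty)\le C\varepsilon e^{-cR/\xi}.$$

*Proof of Proposition 3.4.* For each fixed $\kappa>0$, Lemmas 3.2 and 3.3 give
$$\mathbb P_p(n\le|K|<\infty)\le C_\kappa\,\varepsilon e^{-c\varepsilon^2n}\qquad(\kappa\varepsilon^{-2}\le n\le\varepsilon^{-2-\delta}).\tag{3.2}$$
This proves the first estimate in that range, and (2.10) covers smaller $n$. For $\varepsilon^{-2-\delta}<n\le\varepsilon^{-8}$, use monotonicity in $n$ and the bound $\varepsilon^{-\delta}\ge(\varepsilon^2n)^{\delta/6}$. For $n>\varepsilon^{-8}$, the event forces $\varepsilon^2\operatorname{Cap}(K)\ge c\varepsilon^2n^{5/7}\ge cn^{1/3}$, and Lemma 3.2 applies directly.

For the second estimate, let $n(R)=\lceil\kappa\xi^3R\rceil$. Apply (2.9) with endpoints $p_c-\varepsilon$ and $p_c+3\varepsilon$, and then use (2.2) and (2.10). For a small enough constant $\kappa$, every subgraph $H$ satisfies
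$$\mathbb P_p^H\big(K\not\subset B_R,\ |K|<n(R)\big)\le Ce^{C\kappa R/\xi}\sqrt{\varepsilon R^{-2}e^{-cR/\xi}}\le C\varepsilon e^{-c'R/\xi}.\tag{3.3}$$
Together with (3.2), this settles the case $R\le\xi^{1+2\delta}$.

Now let $R>\xi^{1+2\delta}$. Put $R_0=\xi^{1+\delta}$, $n=n(R_0)$ and $m=\lfloor R/(4R_0)\rfloor-1$. For $1\le i\le m+1$, let $K_i$ be the cluster of the origin inside $B_{4iR_0}$. Let $P_i$ be the set of vertices outside $K_i$ joined to it by an open edge. For $v\in P_i$, let $C_v$ be the cluster of $v$ in $B_{2R_0}(v)\setminus K_i$, so that $C_v\subset K_{i+1}$.

Say that step $i\le m$ *fails* if $|P_i|\le n^2$ and some $v\in P_i$ satisfies both $C_v\not\subset B_{R_0}(v)$ and $\operatorname{Cap}(C_v)<c_0n$. The earlier steps are determined by $K_i$ and the edges touching it. Given these, (3.3) and Lemma 3.3 bound the probability of failure by
$$Cn^2\big(e^{-c'R_0/\xi}+e^{-n^\delta}\big)\le e^{-cR_0/\xi}.$$
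So at least half of the steps fail with probability at most $2^me^{-cmR_0/(2\xi)}\le C\varepsilon e^{-c''R/\xi}$.

Suppose that $K\not\subset B_R$ and that step $i$ does not fail. Some $v\in P_i$ has $C_v\not\subset B_{R_0}(v)$, so either this $C_v$ or $P_i$ itself has capacity at least $c_0n$. Thus $K$ carries a measure $\pi_i$ of mass $c_0n$ and potential at most $1$, supported within distance $3R_0$ of the sphere of radius $4iR_0$. The sum of these measures has potential at most $C+Cn\sum_{j\ge1}(jR_0)^{2-d}\le C$. If fewer than half of the steps fail, it follows that $\operatorname{Cap}(K)\ge cmn\ge c\xi^3R$. Lemma 3.2 completes the proof. ∎

### 3.2 Proof of Theorem 3.1

Put $m=2k-3$. If $\mathbf x$ lies in one cluster, then some tree of $\mathsf{Tr}(k)$ is realised by $m$ edge-disjoint self-avoiding open paths, possibly of length zero. It therefore suffices to prove that
$$\mathbb P_p\Big(\bigcirc_{i=1}^m\{u_i\leftrightarrow v_i\},\text{ all }K_{u_i}\text{ finite}\Big)\le C\prod_{i=1}^mG_{c\varepsilon}(u_i,v_i),\tag{3.4}$$
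where $\bigcirc$ denotes disjoint occurrence.

**Cutting the long paths.** Let $J=\lceil1/\varepsilon\rceil$, and call a path *short* if it has at most $2dJ$ edges. A short $p$-open path remains open at $p_c-\varepsilon$ with probability bounded below. By (2.2), the probability that $u$ and $v$ are joined by a short open path is therefore at most $Cg(u-v)$, where
$$g(x)=\langle x\rangle^{2-d}e^{-c_1\|x\|/\xi}.$$

Let $I$ index the paths that are not short. Cut each of them at $d$ points near each end, choosing the $j$th point among the steps in $((j-1)J,jJ]$ counted from that end. There are $J^{2d}$ ways to do so. Each leaves $2d$ short pieces and a middle piece, running from $y_i$ to $y_i'$ say.

Consider the event
$$\bigcap_{i\in I}\{y_i\leftrightarrow y_i',\ |K_{y_i}|<\infty\}.$$
It is witnessed by the middle pieces together with *closed* edges. It therefore occurs disjointly from all the short connections.

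Apply Reimer's inequality [R], first with $|K_{y_i}|\le n$ so that only finitely many edges matter, and then let $n\to\infty$. After averaging over the cuts, the left side of (3.4) is at most
$$C\sum_I\ \prod_{i\notin I}g(u_i-v_i)\ \mathbb E_p\prod_{i\in I}U_i,$$
where
$$U_i=\sum_{y,y'}\rho(u_i-y)\rho(y'-v_i)\mathbf 1(y'\in K_y,\ |K_y|<\infty),\qquad\rho=J^{-d}g^{*d}.$$
Take half of the exponential factor out of the convolution and apply Young's inequality with exponent $d/(d-1)$. This gives
$$\rho(x)\le C\xi^{-d}e^{-c_1\|x\|/(2\xi)}.$$
By Hölder's inequality and (2.4), it remains to show that, for some $c_2>0$,
$$\|U_i\|_m\le C\xi^{2-d}e^{-c_2\|u_i-v_i\|/\xi}.\tag{3.5}$$

**Moments of the smoothed connection.** Take $c_2\le c_1/4$ and define
$$S_y=|K_y|\,e^{c_2\operatorname{diam}(K_y)/\xi},\qquad w(y)=\xi^{-d}e^{-c_1\|y-u_i\|/(4\xi)},\qquad Y=\sum_yw(y)S_y\mathbf 1(S_y<\infty).$$
The triangle inequality gives $e^{c_2\|u_i-v_i\|/\xi}U_i\le C\xi^{-d}Y$. So (3.5) follows once we show that $\|Y\|_m\le C/\varepsilon$.

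Write $M=\varepsilon^2n$. If $M$ is large and $S_0\ge n$, then either $|K|\ge\sqrt M\varepsilon^{-2}$ or $\operatorname{diam}(K)\ge\xi(\log M)/(2c_2)$. For bounded $M$ we use (2.10). Proposition 3.4 thus shows that, if $c_2$ is small enough in terms of $m$,
$$\mathbb P_p(n\le S_0<\infty)\le Cn^{-1/2}(1+M)^{-3m}.$$
Put $a_n=n^{-1/2}(1+M)^{3/2}$. Then $\mathbb P_p(S_0\ge n)\le Ca_n$. Also $n\|w\|_\infty\le n\varepsilon^3\le a_n$, because $d\ge6$.

Let $Y_n=\sum_yw(y)\mathbf 1(n\le S_y<2n)$. Expand $Y_n^m$ and group the $m$ points according to their clusters.

- The first point contributes at most $C\,\mathbb P_p(n\le S_0<\infty)$, since $\|w\|_1\le C$.
- A point in a cluster already met contributes at most $2n\|w\|_\infty\le 2a_n$.
- A point in a new cluster contributes at most $C\,\mathbb P_p(S_0\ge n)\le Ca_n$. Indeed, given the earlier clusters, its cluster is a percolation cluster in their complement, and $S_y$ is increasing.

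Hence $\mathbb E_pY_n^m\le Ca_n^{m-1}n^{-1/2}(1+M)^{-3m}\le Cn^{-m/2}(1+M)^{-m}$. Summing over powers of two,
$$\|Y\|_m\le\sum_n2n\|Y_n\|_m\le C\sum_n\frac{n^{1/2}}{1+\varepsilon^2n}\le\frac C\varepsilon.\qquad∎$$

## 4 The subcritical window

We first reduce Theorem 1.1 to the window. Passing to subsequences, we may assume that $\varepsilon\operatorname{diam}(\mathbf x)^2$ either diverges or stays bounded.

The lines of any diagram have total length at least $\operatorname{diam}(\mathbf x)$. So Theorem 3.1 and (2.4) give, for small $c$,
$$T_p(\mathbf x)+G_{s(p)}(\mathbf x)\le Ce^{-c\sqrt\varepsilon\operatorname{diam}(\mathbf x)}G_{cs(p)}(\mathbf x).$$
This settles the first case. In the second case $G_{s(p)}(\mathbf x)\asymp G(\mathbf x)$ by Lemma 2.1(b). It then suffices to prove that
$$T_p(\mathbf x)=\mathsf A_kG_{s(p)}(\mathbf x)+o(G(\mathbf x))\tag{4.1}$$
when $\mathbf x\subset B_r$, $\varepsilon r^2=O(1)$ and $\operatorname{sep}(\mathbf x)\to\infty$. In this section we do so for $p\le p_c$.

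### 4.1 Thinning the critical configuration

Let $\omega_0$ be critical percolation. Remove each open edge at an independent exponential time of mean one, and let $\omega_t$ be the configuration at time $t$. Its law is $\mathbb P_{p_ce^{-t}}$.

Let $\mathcal C_t$ be the event that $\mathbf x$ is connected in $\omega_t$. On this event let $\mathrm{Piv}_t$ be the set of its open pivotals, and otherwise let $\mathrm{Piv}_t=\emptyset$. Put $N=|\mathrm{Piv}_0|$. Let $\mathcal C_t'\supset\mathcal C_t$ be the event that $\mathcal C_0$ holds and no edge of $\mathrm{Piv}_0$ is removed by time $t$. Thus
$$\mathbb P(\mathcal C_t'\mid\omega_0)=e^{-tN}\mathbf 1_{\mathcal C_0}.$$

**Lemma 4.1.** *If $\mathbf x\subset B_r$, then*
$$\mathbb E|\mathrm{Piv}_t\setminus\mathrm{Piv}_0|\le Ct^{1/4}r^2G(\mathbf x),\qquad\mathbb P(\mathcal C'_t\setminus\mathcal C_t)\le Ct^{5/4}r^2G(\mathbf x).$$

*Proof of Lemma 4.1.* Let $f\in\mathrm{Piv}_t\setminus\mathrm{Piv}_0$, and take a minimal tree in $\omega_t$ containing $\mathbf x$. Removing $f$ splits this tree in two. Some path in $\omega_0\setminus\{f\}$, edge-disjoint from the tree, joins a vertex $u$ of one part to a vertex $v$ of the other. This path must use an edge removed by time $t$.

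Mark an endpoint $z$ of $f$. We obtain a realisation of a tree in $\mathsf{TrSub}(k,1)$, with $u$ and $v$ lying on different lines. Apply the BK inequality, either ignoring the removed edge or summing over its position. The extra path costs at most
$$C\min\big(\langle u-v\rangle^{2-d},\ t\langle u-v\rangle^{4-d}\big)\le Ct^{1/4}\langle u-v\rangle^{5/2-d}.$$
By (2.5), summing over $u$ and $v$ multiplies the diagram by at most
$$Ct^{1/4}\sup_y\sum_{u,v}\langle u\rangle^{2-d}\langle u-v\rangle^{5/2-d}\langle v-y\rangle^{2-d}\le Ct^{1/4},$$
since $d>13/2$. Summing over $z$ and using Lemma 2.1(b) proves the first bound.

On $\mathcal C_t'\setminus\mathcal C_t$, the connection is broken at some time $t'\le t$ by the removal of an edge that is pivotal just before that time but is not in $\mathrm{Piv}_0$. Edges are removed at rate one, so integrating the first bound gives the second. ∎

### 4.2 Proof of Theorem 1.1 below $p_c$

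We use the following critical input. Let $\mathcal T\in\mathsf{TrSub}(k,\ell)$, and let $\mathbf e=(e_1,\dots,e_\ell)$ be oriented edges at the origin. Let $\Psi_{\mathcal T}(\mathbf x;\mathbf z,\mathbf e)$ be the event that the branch points of $\mathcal T$ can be placed so that:

- the connections along the edges of $\mathcal T$ occur disjointly;
- each $z_i+e_i$ is an open pivotal for the connection between the two neighbours of $z_i$ in $\mathcal T$.

Theorem 5.4 of [BH], summed over $\mathbf e$, states that
$$\sum_{\mathbf e}\mathbb P_{p_c}\big(\Psi_{\mathcal T}(\mathbf x;\mathbf z,\mathbf e)\big)\sim(2C_{\rm piv})^\ell\,\mathsf A_k\,G_{\mathcal T}(\mathbf x;\mathbf z)\qquad\text{as }\operatorname{sep}(\mathbf x,\mathbf z)\to\infty.\tag{4.2}$$

Define the measure $\mathsf Q=\sum_{\mathcal T\in\mathsf{Tr}(k)}\mathbb P_{p_c}(\,\cdot\cap\Psi_{\mathcal T}(\mathbf x))$. It dominates $\mathbb P_{p_c}(\,\cdot\cap\mathcal C_0)$. By (1.1) and the case $\ell=0$ of (4.2), the total masses of these two measures differ by $o(G(\mathbf x))$. Put $t=\log(p_c/p)=O(r^{-2})$. Lemma 4.1 then gives
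$$T_p(\mathbf x)=\mathsf Q[e^{-tN}]+o(G(\mathbf x)).\tag{4.3}$$

Fix $M\ge1$ and let $B=B_{Mr}$. Define
$$N_B=\tfrac12\#\{(z,e):z\in B,\ z+e\in\mathrm{Piv}_0\},$$
so that $N_{\mathbb Z^d}=N$. We compute the moments of $N_B$.

Fix $\mathcal T\in\mathsf{Tr}(k)$ and suppose that $\Psi_{\mathcal T}(\mathbf x)$ holds. An edge of $\mathrm{Piv}_0$ splits the leaves into two groups, and this partition identifies the line of $\mathcal T$ that must cross it. The pivotals on one line are crossed in a determined order. Consequently, when the points $\mathbf x,\mathbf z$ are well separated,
$$\Psi_{\mathcal T}(\mathbf x)\cap\{z_i+e_i\in\mathrm{Piv}_0\text{ for all }i\}=\bigsqcup_{\mathcal T'}\Psi_{\mathcal T'}(\mathbf x;\mathbf z,\mathbf e),$$
where $\mathcal T'$ runs over the subdivisions of $\mathcal T$ in $\mathsf{TrSub}(k,\ell)$.

For arbitrary $\mathbf z$, the BK inequality bounds the probability of the left side by $C_\ell G(\mathbf x;\mathbf z)$. By (2.6), the tuples $\mathbf z\in B^\ell$ with $\operatorname{sep}(\mathbf x,\mathbf z)\le R$ therefore contribute $O(R^2r^{2\ell-2}G(\mathbf x))$ in total. Thus (4.2) and (2.7) give
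$$\mathsf Q[N_B^\ell]=\mathsf A_k\,\mathbf M_{\mathbf x}\big[(C_{\rm piv}O_B)^\ell\big]+o\big(r^{2\ell}G(\mathbf x)\big)\qquad(\ell\ge0).$$

Again by (2.6), we have $\mathbf M_{\mathbf x}[(O_B/r^2)^\ell]\le\ell!\,(CM^2)^\ell G(\mathbf x)$. The method of moments therefore applies along subsequences, after dividing by $G(\mathbf x)$. It yields
$$\mathsf Q[e^{-tN_B}]=\mathsf A_k\,\mathbf M_{\mathbf x}[e^{-tC_{\rm piv}O_B}]+o(G(\mathbf x)).$$
By the BK inequality and Lemma 2.1(b), replacing $N_B$ by $N$ and $O_B$ by $O$ changes each side by $O(M^{4-d}G(\mathbf x))$.

Finally, $tC_{\rm piv}=s(p)+o(r^{-2})$ and $|\partial_sG_s(\mathbf x)|\le Cr^2G(\mathbf x)$. Letting $M\to\infty$ and using (4.3) proves (4.1). ∎

## 5 Crossing the critical point

Put
$$p_r(\lambda)=p_c\Big(1+\frac{\lambda}{C_{\rm piv}r^2}\Big),$$
so that $s(p_r(\lambda))=|\lambda|r^{-2}$ for real $\lambda$. Recall that $\sigma=|K|/(A^2Vr^4)$.

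The subcritical limits depend on $|\lambda|$, which is not analytic at zero. After weighting by $e^{-h\sigma}$ they depend instead on $\sqrt{\lambda^2+2h}$, which is. The next lemma exploits this.

**Lemma 5.1 (Continuation).** *Let $r=r_n\to\infty$, and let $F_n\ge0$ be functions of $K$ that vanish when $K$ is infinite. Let $\pi$ be a measure on $[0,\infty)$ with $\int e^{-h\sigma}d\pi<\infty$ for every $h>0$. Suppose that:*

1. *for each $h>0$ and each compact set of real $\lambda$, the quantities $\mathbb E_{p_r(\lambda)}[F_ne^{-h\sigma}]$ are uniformly bounded for large $n$;*
2. *for each $\lambda<0$ and integer $\ell\ge0$, we have $\mathbb E_{p_r(\lambda)}[F_n\sigma^\ell]\to\int\sigma^\ell e^{-\lambda^2\sigma/2}d\pi$.*

*Then for every $h>0$, locally uniformly in $\lambda\in\mathbb R$,*
$$\mathbb E_{p_r(\lambda)}[F_ne^{-h\sigma}]\to\int e^{-(h+\lambda^2/2)\sigma}d\pi.$$

*Proof of Lemma 5.1.* For $\lambda<0$, the measure $e^{-\lambda^2\sigma/2}\pi$ has an exponential moment. The conclusion then follows from the second hypothesis by the method of moments.

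The left side is a sum over finite clusters of terms $F_ne^{-h\sigma}p^i(1-p)^j$ with $i+j\le D|K|$, so it makes sense for complex $\lambda$. Suppose that $|\operatorname{Im}\lambda|<c\sqrt h$. By (2.8), the sum of the absolute values of these terms is at most $\mathbb E_{p_r(\operatorname{Re}\lambda)}[F_ne^{-h\sigma/2}]$.

By the first hypothesis, the left sides are therefore holomorphic and uniformly bounded on each bounded rectangle in this strip, for large $n$. The right side is holomorphic in the same strip. Vitali's theorem extends the convergence from the negative axis to the whole strip. ∎

### 5.1 Proof of Theorem 1.1 above $p_c$

We must prove (4.1) along a sequence with $p>p_c$. Translate so that $x_1=0$, and take $r=s(p)^{-1/2}$. Then $p=p_r(1)$ and $r\to\infty$. Let
$$F_n=\frac{\mathbf 1(\mathbf x\subset K,\ |K|<\infty)}{\mathsf A_kG(\mathbf x)}.$$
Theorem 3.1 gives the first hypothesis of Lemma 5.1.

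Sample $O$ from $\mathbf M_{\mathbf x}/G(\mathbf x)$, and let $\pi_n$ be the law of the time at which an independent standard Brownian motion first hits $O/r^2$. By (2.7),
$$\int e^{-\lambda^2\sigma/2}d\pi_n=\frac{G_{|\lambda|/r^2}(\mathbf x)}{G(\mathbf x)}.\tag{5.1}$$
Pass to a subsequence along which $\pi_n$ converges vaguely to a measure $\pi$ on $[0,\infty)$.

Fix $\lambda<0$ and put $s=|\lambda|r^{-2}$. Apply the subcritical case of Theorem 1.1 to $k+\ell$ points and sum over the last $\ell$ of them:
$$\mathbb E_{p_r(\lambda)}\big[|K|^\ell;\mathbf x\subset K\big]=\mathsf A_{k+\ell}\sum_{\mathbf z}G_s(\mathbf x,\mathbf z)+o\big(r^{4\ell}G(\mathbf x)\big).$$
To justify the error term, use Theorem 3.1 and Lemma 2.1(a). They show that $\sum_{\mathbf z}G_{cs}(\mathbf x,\mathbf z)=O(r^{4\ell}G(\mathbf x))$. They also show that the tuples with $\operatorname{sep}(\mathbf x,\mathbf z)\le R$ contribute only $O(R^dr^{4\ell-4}G(\mathbf x))$ to either side.

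By Lemma 2.1(a) and (5.1),
$$\sum_{\mathbf z}G_s(\mathbf x,\mathbf z)=\Big(-\frac1s\,\partial_s\Big)^\ell G_s(\mathbf x)=r^{4\ell}G(\mathbf x)\int\sigma^\ell e^{-\lambda^2\sigma/2}d\pi_n.$$
Since $\mathsf A_{k+\ell}=(A^2V)^\ell\mathsf A_k$, the second hypothesis of Lemma 5.1 holds. Taking $\lambda=1$ in that lemma gives
$$\mathbb E_p[F_ne^{-h\sigma}]\to\int e^{-(h+1/2)\sigma}d\pi\qquad(h>0).$$

It remains to remove $h$. Theorem 3.1 for $k+1$ points and Lemma 2.1(a) give
$$0\le\mathbb E_p[F_n(1-e^{-h\sigma})]\le h\,\mathbb E_p[F_n\sigma]\le Ch.$$
Hence $\mathbb E_p[F_n]\to\int e^{-\sigma/2}d\pi$. By (5.1), this is also the limit of $G_{s(p)}(\mathbf x)/G(\mathbf x)$. Every subsequence thus has a further subsequence satisfying (4.1), and the theorem follows. ∎

### 5.2 Proof of Theorem 1.2

Let $f\ge0$ be a bounded Lipschitz function of the distances and positions of points $x_0,\dots,x_m$, where $m\ge1$. With $x_0=0$, define
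$$\Gamma_f=\frac1{(A^2Vr^4)^m}\sum_{x_1,\dots,x_m\in K}f\Big(\Big(\frac{d_{\rm piv}(x_i,x_j)}{C_{\rm piv}r^2}\Big)_{i,j},\Big(\frac{x_i}r\Big)_i\Big).$$
Define $\Gamma_f$ on the continuum tree by the corresponding integral against its mass measure.

**The subcritical limit.** We claim that for $\lambda<0$,
$$AVr^2\,\mathbb E_{p_r(\lambda)}[\Gamma_f]\to\mathbb N\big[e^{-\lambda^2\sigma/2}\Gamma_f\big].\tag{5.2}$$
By Theorem 3.1, tuples not contained in $B_{Mr}$ contribute $O(e^{-cM})$ to the left side. So we may assume that $f$ vanishes unless all rescaled positions lie in $B_M$. Lemma 2.1(b) gives
$$\sum_{x_1,\dots,x_m\in B_{Mr}}G(\mathbf x)\le C_M\sum_{x_1,\dots,x_m}G_{r^{-2}}(\mathbf x)\le C_Mr^{4m-2}.\tag{5.3}$$

Use the thinning of Section 4 with $t=\log(p_c/p_r(\lambda))$. On $\mathcal C_t$, the pivotal distances in $\omega_t$ and $\omega_0$ differ by at most $|\mathrm{Piv}_t\setminus\mathrm{Piv}_0|$. Lemma 4.1 and (5.3) therefore allow us to replace the expectation at $p_r(\lambda)$ by the critical expectation with an extra factor $e^{-tN}$ in each term. The total error after multiplying by $r^2$ is $O(r^{-1/2})$.

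Now $tN=(|\lambda|+o(1))\Lambda$, where $\Lambda$ is the length of the tree spanned by the points in the rescaled pivotal metric. This length is a continuous function of the pairwise distances. The critical convergence of distances and positions [BH, Theorem 1.6] thus gives the limit $\mathbb N[\Gamma_{fe^{-|\lambda|\Lambda}}]$.

The required uniform integrability holds. By (2.1), the event $\{\sigma<a\}$ contributes $O(a^{1/2})$. By Cauchy–Schwarz, Theorem 3.1, (2.1) and (5.3) with $2m$ points, the event $\{\sigma>b\}$ contributes $O(b^{-1/4})$.

Given the spanned tree, the remaining subtrees of the continuum tree form a Poisson process of intensity $\text{length}\otimes\mathbb N$ [LG, DL]. The conditional mean of $e^{-\lambda^2\sigma/2}$ is therefore $e^{-|\lambda|\Lambda}$. This is the identity underlying the pruning of the continuum tree [AP, AD], and it proves (5.2).

**Finite clusters.** Apply Lemma 5.1 with
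$$F_n=AVr^2\,\Gamma_f\mathbf 1(|K|<\infty),\qquad\pi=\mathbb N[\Gamma_f;\sigma\in\cdot\,].$$
The first hypothesis follows from (2.10), because $\Gamma_fe^{-h\sigma}\le C\min(\sigma,1)$. The second follows from (5.2), because $\sigma^\ell\Gamma_f$ is again of the form $\Gamma_{f'}$. Convergence of Laplace transforms gives, for every continuous $\psi$ with compact support in $(0,\infty)$ and every real $\lambda$,
$$AVr^2\,\mathbb E_p[\Gamma_f\psi(\sigma)]\to\mathbb N\big[e^{-\lambda^2\sigma/2}\Gamma_f\psi(\sigma)\big].\tag{5.4}$$

To strengthen the topology, let $0\le F'\le1$ be a function of $K$ supported on $\{a\le\sigma\le b\}$. Apply (2.9) with endpoints $p_c$ and $2p-p_c$, and then use (2.10). This gives
$$r^2\,\mathbb E_p[F']\le C_{a,b}\big(r^2\,\mathbb E_{p_c}[F']\big)^{1/2}.$$
At $p_c$, the laws of $X_r$ are tight and the three rescaled distances are uniformly close [BH, Theorem 6.1 and Lemma 6.7]. The last display transfers both properties to $p$ on $\{a\le\sigma\le b\}$.

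It also shows that every subsequential limit is absolutely continuous with respect to $\mathbb N$. The mass measure in such a limit therefore has full support. By the reconstruction theorem for marked spaces [DGP], the limit is then determined by (5.4).

Finally, Proposition 3.4 and (2.1) give $r^2\mathbb P_p(b<\sigma<\infty)\le Cb^{-1/2}$. Letting $b\to\infty$ proves part 1.

**Balls in the whole cluster.** Let $\psi$ be continuous with compact support in $[0,\infty)$. Distances within $X_r^t$ are realised inside the ball of radius $2t$. Hence $F(X_r^t)\psi(\sigma_{2t})$ is $n$-local with $n=O(r^4)$, and it vanishes unless $\sigma\ge a$. By (2.8) and (2.10), the polynomials
$$\lambda\mapsto AVr^2\,\mathbb E_{p_r(\lambda)}\big[F(X_r^t)\psi(\sigma_{2t})\big]$$
are uniformly bounded on compact subsets of $\mathbb C$.

Restriction to a ball is continuous at $\mathbb N$-almost every $X$, since the tree is geodesic and a given sphere has zero mass. For $\lambda<0$, part 1 and the branching property therefore identify the limit of these polynomials as
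$$\mathbb N\big[e^{-\lambda^2\sigma/2}F(X^t)\psi(\sigma_{2t})\big]=\mathbb N\big[e^{\lambda Z_{2t}-\lambda^2\sigma_{2t}/2}F(X^t)\psi(\sigma_{2t})\big].$$
For every real $\lambda$, the process $e^{\lambda Z_u-\lambda^2\sigma_u/2}$ is the Girsanov martingale for the mechanism $u^2/2-\lambda u$ [AD]. The right side thus converges absolutely for all real $\lambda$ and is entire. Vitali's theorem gives locally uniform convergence for all $\lambda$.

Comparison with the parameter $p_c-r^{-2}$, as in Section 3.2, shows that a chemical ball of radius $O(r^2)$ has mean volume $O(r^2)$. Hence $r^2\mathbb P_p(\sigma_{2t}>b)\le C/b$. We may therefore let $\psi\uparrow1$, and the martingale property replaces $2t$ by $t$ in the density. This proves part 2. ∎

### 5.3 Proof of Corollary 1.3

Sum Theorem 1.1 with $k=m+1$ and $x_1=0$ over the other $m$ points. We have $\sum_xG_s(0,x)=1/s$ and $|\mathsf{Tr}(m+1)|=(2m-3)!!$. Tuples of bounded separation are negligible by Theorem 3.1 and Lemma 2.1(a). This gives the moments.

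For $\theta$, consider the polynomials $\lambda\mapsto AVr^2\,\mathbb P_{p_r(\lambda)}(\sigma\ge1)$. They are uniformly bounded on compact subsets of $\mathbb C$ by (2.8) and (2.10). The function
$$I(\lambda)=\mathbb N(\sigma\ge1)+\mathbb N\big[1-e^{-\lambda^2\sigma/2};\sigma<1\big]$$
is entire. For real $\lambda$ it satisfies $\mathbb N[e^{-\lambda^2\sigma/2};\sigma\ge1]=I(\lambda)-|\lambda|$.

By Theorem 1.2, the polynomials converge to $I(\lambda)+\lambda$ for $\lambda<0$. By Vitali's theorem they do so for all $\lambda$. At $\lambda=1$ the finite clusters account for $I(1)-1$, so $AVr^2\theta(p_r(1))\to2$. ∎
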